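\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\alf}{\mathscr{A}}
\newcommand{\dbar}{\bar d}
\newcommand{\held}{\mathsf{held}}
\newcommand{\idle}{\mathsf{idle}}
\newcommand{\park}{\mathsf{park}}
\newcommand{\catch}{\mathsf{catch}}
\newcommand{\mE}{\mathsf{E}}
\newcommand{\mJ}{\mathsf{J}}
\newcommand{\mR}{\mathsf{R}}
\DeclareMathOperator{\Aut}{Aut}

\title[Minimal shift spaces without characteristic measures]{Minimal examples of multidimensional shift spaces without characteristic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

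\begin{abstract}
A probability measure on a dynamical system is characteristic if every automorphism preserves it. Frisch and Tamuz asked whether such a measure must exist when the system is a shift space, and whether it must exist when the system is minimal. Frisch, Seward and Zucker found minimal counterexamples, but their construction does not give shift spaces over a finite alphabet. We show that even the two hypotheses together do not suffice. For every $d\ge3$ we construct a free minimal $\Z^d$ shift space of zero entropy with three automorphisms of order two that preserve no common probability measure. We follow the scheme used by Can, Konieczny, Kupsa and Kwietniak to build minimal $\dbar$-approachable shifts: minimality is forced by a hierarchy of insertions, while invariant measures are controlled through the pseudometric $\dbar$.
\end{abstract}
\maketitle

Let $\alf$ be a finite alphabet and let $G$ be a countable group. A \emph{shift space} over $G$ is a nonempty closed subset $X\subseteq\alf^G$ invariant under translations. The homeomorphisms of $X$ that commute with the translations form its \emph{automorphism group} $\Aut(X)$. Following Frisch and Tamuz \cite{FT}, a Borel probability measure on $X$ is \emph{characteristic} if it is preserved by $\Aut(X)$. The same definition applies to any action of $G$ on a compact space.

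For $G=\Z^d$ the translations are themselves automorphisms, so a characteristic measure is a fixed point for the action of $\Aut(X)$ on the simplex of invariant measures. There is such a point if $X$ has a finite orbit, a unique measure of maximal entropy, or an amenable automorphism group. Frisch and Tamuz proved that there is one for every zero-entropy shift space over $\Z$. Further sufficient conditions were found by Cyr and Kra \cite{CK}, by Cyr, Kra and Petite \cite{CKP}, and by Coles, Cyr, Kra and Pavlov \cite{CCKP}.

Two questions were raised in \cite{FT}. The first was whether every shift space over $\Z$ has a characteristic measure; the authors added that they knew no counterexample over any countable group. The second was whether a minimal system can fail to have one. Frisch, Seward and Zucker \cite{FSZ} answered the second question by constructing such a minimal flow for every countably infinite group $G$. This is the work closest to ours. Their flows consist of configurations on $G\times F_2$, so from the point of view of $G$ the alphabet is infinite, and the construction does not make the action of $G$ expansive. As far as we know, the existence of a \emph{minimal shift space} without a characteristic measure has remained open for every group.

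Here we construct one over $\Z^d$ for every $d\ge3$, see Theorem~\ref{thm:main}. It is free and has zero entropy, so the theorem of Frisch and Tamuz on zero entropy does not extend to these dimensions even for minimal shifts. We also obtain minimal examples over all groups that map onto $\Z^3$ (Corollary~\ref{cor:quot}). We do not treat $\Z$ or $\Z^2$.

Our method comes from the minimal $\dbar$-approachable shift of Can, Konieczny, Kupsa and Kwietniak \cite{CKKK}, who credit the ideas behind that example to Oprocha. There, a word of each new generation consists of many words of the previous generation followed by a list of all of them. The list forces minimality. The changes are small in $\dbar$, so properties of invariant measures survive (see also \cite{KKK}, and \cite{FW} for an earlier use of sparse overwriting).

The property that we want to survive is the \emph{absence} of an invariant measure for the action of $\Z_2*\Z_2*\Z_2$ on its boundary. Section~\ref{sec:dbar} shows that it tolerates $\dbar$-small errors. The new difficulty is that the automorphisms act on the inserted lists too, and the boundary action drives their entries together. The lists must therefore be rebuilt continually, by local and reversible rules. In Section~\ref{sec:line} this is done by small machines, which we call robots. They are made reversible by recording their history, as in Bennett \cite{Bennett}. The result is a minimal $\Z$-system over an infinite alphabet whose automorphisms only change prefixes of stacks. In Section~\ref{sec:examples} we spread each stack over a plane, using a version of the H-tree layout from circuit design \cite{MR}, and the alphabet becomes finite. Notation is fixed in Section~\ref{sec:def}.

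\section{Definitions}\label{sec:def}

\subsection{Words and the function $\dbar$}
Let $S=\{a,b,c\}$. A word over $S$ is \emph{reduced} if no two consecutive letters are equal. We write $u^{-1}$ for the word $u$ read backwards and $\varnothing$ for the empty word. Reduced words are the elements of $\Gamma=\langle a,b,c\mid a^2,b^2,c^2\rangle$. For sequences $x,y$ we put
\[
\dbar(x,y)=\limsup_{n\to\infty}\frac1n|\{0\le j<n:x_j\ne y_j\}|.
\]
The shift on sequences indexed by $\Z$ is denoted by $\sigma$.

\subsection{Robots}
A \emph{stack} is a finite or infinite binary word, whose beginning is its top. A \emph{robot} consists of a control state and three stacks: the \emph{history}, the \emph{left tape} and the \emph{right tape}. The control state is either $\held$, or a pair made of a \emph{mode} in $\{\mE,\mJ,\mR\}$ and a \emph{heading} in $\{+,-\}$. A \emph{configuration} on an interval of $\Z$ places one robot at each site. We use the following finite sets of objects.
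\begin{itemize}
\item An \emph{action} is either \emph{void}, or names a side (left or right) and an operation on the neighbour on that side. The operations are: exchange places with it, set its control state to a given value, or push a given bit on a given one of its stacks.
\item An \emph{order} is an action, or the symbol $\catch$ together with a side.
\item A \emph{command} assigns a new mode and an order to each pair (mode, letter of $S$). The command $\idle$ keeps the mode and orders the void action. We add one more command, $\park$, which has the same effect as $\idle$ but a different name.
\item A \emph{cell} specifies, for each heading, a command and whether to turn.
\item A \emph{record} is either the symbol $\bot$, or a list made of a letter of $S$, an action, two control states and an element of $\{-1,0,1\}$. In the latter case it \emph{carries} that letter.
\end{itemize}
Fix $\lambda$ and injective codings of cells and of records by binary words of length $\lambda$. If a robot is not held, we require that its history begins with a record (the \emph{top record}) and that its right tape begins with a cell (the \emph{current cell}). This cell and the heading determine the \emph{current command}.

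A robot is \emph{quiet} if it is not held, its current command is $\idle$ or $\park$, and its top record is $\bot$ or has a void action. It is \emph{parked} if it is quiet and its current command is $\park$.

A robot that is not held, and whose top record does not carry $s\in S$, \emph{executes} $s$ as follows.
\begin{enumerate}[(1)]
\item It applies the current command to its mode and to $s$, and adopts the new mode. An order $\catch$ becomes the action ``set the neighbour to $\held$'' if the neighbour on the named side is parked, and becomes void otherwise. The action is performed.
\item If the current cell says to turn, it reverses its heading. Otherwise it moves one cell from the top of the right tape to the left tape (heading $+$), or from the top of the left tape to the right tape (heading $-$).
\item It pushes on its history a record of $s$, of the action, of the previous control states of itself and of the neighbour acted upon (a fixed value if there is none), and of the movement of the tape.
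\end{enumerate}
The record contains all that is needed to undo the execution.

Every eventually periodic sequence of commands with even period can be stored on a finite tape. The preperiod is read once with heading $+$, and the period is folded onto a row of cells with a turn at each end. The \emph{fresh robot following} this sequence has that tape, history $\bot$ and mode $\mR$. The \emph{fresh idler} follows $\idle,\idle,\ldots$; its tape is a single cell with two commands $\idle$ and two turns, which we call \emph{blank}.

\subsection{Steps}
Let $x,y$ be configurations on an interval $I$ and let $s\in S$. An \emph{$s$-step} between $x$ and $y$ is a partition of $I$ into single sites and pairs of adjacent sites, such that on each member one of the following happens in passing from $x$ to $y$ or from $y$ to $x$. The direction may depend on the member.
\begin{enumerate}
\item[(T0)] A single held robot stays unchanged.
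\item[(T1)] A single robot executes $s$ and its action is void.
\item[(T2)] One robot of a pair executes $s$ and performs a nonvoid action on the other. The latter undergoes no further change, and is held or quiet both before and after.
\end{enumerate}
An order $\catch$ must point to a site of $I$, and is evaluated in the configuration from which that execution starts. We say that $x'$ \emph{extends} $x$ if it is obtained by appending words at the bottoms of the stacks of $x$.

\begin{lem}\label{lem:step}
\begin{enumerate}[(1)]
\item Given $x$ and $s$, there is at most one $y$ joined to $x$ by an $s$-step. We write $y=x\cdot s$; then $x=y\cdot s$.
\item The robot at site $z$ in $x\cdot s$ is obtained from the robot at one of the sites $z-1,z,z+1$ in $x$ by changing its control state and replacing, in each stack, a prefix of length at most $\lambda$ by a word of length at most $\lambda$. All these choices depend only on $s$, on the control states, and on the top $\lambda$ bits of the stacks at these three sites.
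\item If $x\cdot s$ is defined and $x'$ extends $x$, then $x'\cdot s$ is defined and extends $x\cdot s$.
\item Concatenating $s$-steps on adjacent intervals gives an $s$-step.
\end{enumerate}
\end{lem}
\begin{proof}
Assign an intention to each robot of $x$ that is not held: to undo its last execution if its top record carries $s$, and to execute $s$ otherwise. A robot in (T1), and the executing robot in (T2), must follow this intention. The intention of a quiet robot involves only the void action. Hence the executing robots in (T2) are exactly those whose intention involves a nonvoid action. This determines the pairs, and then $y$, in the local way described in (2). The definition of a step is symmetric in $x$ and $y$, so (1) follows. For (3) and (4), use the same partitions and the same executions.
\end{proof}

For a word $u$ we obtain $x\cdot u$ by applying the letters from left to right.

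\section{$\dbar$-distance vs. invariant measures}\label{sec:dbar}

Suppose that each robot only pushes $s$ when its top record does not carry $s$, and pops it when it does. Then applying $s$ reverses the truth of ``the top record carries $s$'' at every site. This is the familiar obstruction to an invariant measure on the boundary of $\Gamma$. It persists if the reversal fails on a set of small density.

\begin{prop}\label{prop:dbar}
Let $\sigma$ be a homeomorphism of a compact metric space $W$, and let $\tau_s$, $s\in S$, be homeomorphisms commuting with it. Let $C_s$, $s\in S$, be pairwise disjoint Borel sets, and put $\chi_s(w)=(\mathbf 1_{C_s}(\sigma^jw))_{j\in\Z}$. If
\[
\dbar\big(\chi_s(w),\chi_s(\tau_sw)\big)>\tfrac23\qquad\text{for all }w\in W,\ s\in S,
\]
then no probability measure is invariant under $\sigma,\tau_a,\tau_b,\tau_c$.
\end{prop}
\begin{proof}
For such a measure $\mu$, the ergodic theorem gives
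\[
2\mu(C_s)\ge\mu(C_s\triangle\tau_s^{-1}C_s)=\int\dbar\big(\chi_s(w),\chi_s(\tau_sw)\big)\,d\mu(w)>\tfrac23 .
\]
Three disjoint sets cannot all have measure greater than $1/3$.
\end{proof}

\section{A minimal system of robots}\label{sec:line}

We construct configurations $\beta_0,\beta_1,\ldots$ on longer and longer intervals, so that $\beta_k\cdot u$ contains a copy of $\beta_{k-1}$ for \emph{every} word $u$. The copy is produced in a box by a robot that guesses the coming letters and overwrites the box accordingly. There is a box for every guess and every starting time, so at each moment some guess is right. Most of the work is to check that overwriting a box does not stop the smaller boxes inside it from doing the same.

\subsection{Blocks and boxes}
Put $M_0=T_0=1$. For each $k\ge1$ we shall define integers $m_k\le M_k$, with $M_k$ even and $M_k>T_{k-1}$, and we put $T_k=5M_k$. For each reduced word $v$ of length $m_k$ we shall define a sequence of $M_k$ commands, the \emph{cycle of level $k$ and type $v$}. Its positions are numbered from $0$. It contains exactly two commands $\park$, called \emph{left} and \emph{right}. A robot following a cycle repeats it periodically.

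A \emph{$0$-block} is an interval of $32$ sites. A \emph{$k$-box} consists of a $(k-1)$-block, its \emph{interior}, and one more site at each end, its \emph{docks}. A \emph{$k$-block} consists of three $(k-1)$-blocks, then a row of $k$-boxes, then three more $(k-1)$-blocks. These are its \emph{parts}, and the six $(k-1)$-blocks are called \emph{bare}. The row contains one box for each \emph{label} $(v,\theta,u)$, where $v,u$ are reduced words, $|v|=m_k$, $|u|<2M_k$ and $0\le\theta<M_k$.

Thus the blocks and boxes inside a $k$-block are pairwise nested or disjoint. For $j\le k$, a $k$-block is a concatenation of $j$-blocks separated by at most two docks.

Let $\beta_0$ consist of $32$ fresh idlers. For $k\ge1$ define $\beta_k$ on a $k$-block as follows. Each bare block carries $\beta_{k-1}$. The box labelled $(v,\theta,u)$ has $\beta_{k-1}\cdot u^{-1}$ in its interior and a fresh idler at its right dock. Its left dock holds a fresh robot following $|u|+\theta$ commands $\idle$ and then the cycle of type $v$. Finally, append zeros to every stack shorter than $k$ until it has length $k$.

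A configuration on a block or a box is \emph{rich} if
\begin{enumerate}
\item[(R1)] for every $j\ge0$, each $(j+2)$-block in it contains a $j$-block on which the configuration extends $\beta_j$;
\item[(R2)] each $0$-block in it has at most two robots that are not quiet.
\end{enumerate}
An extension of a rich configuration is rich.

A \emph{situation} is a pair $(x,s)$ made of a configuration and a letter, which we think of as the last letter applied. A \emph{run} from $(x,s)$ applies the letters of a reduced word not beginning with $s$. The situations met along runs, including $(x,s)$, are the \emph{futures} of $(x,s)$. An \emph{idler} in $(x,s)$ is a quiet robot whose current cell is blank and whose top record is $\bot$ or carries $s$. Left alone, an idler remains an idler along every run.

\begin{defn}\label{def:clean}
We define \emph{fair} and \emph{clean} situations by induction. On a $0$-block, both words mean that all robots are idlers.

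A situation on a $k$-box is \emph{initial} if one dock holds an idler, the other holds a fresh robot, called the \emph{owner}, and one of the following holds.
\begin{enumerate}[(i)]
\item The owner follows a cycle of level $k$, starting from the command $\park$ (left or right) that corresponds to its dock, and the interior is fair.
\item The owner is at the left dock and follows $r<3M_k$ commands $\idle$ and then a cycle of level $k$ from position $0$. The interior is $\beta_{k-1}\cdot u^{-1}$, with $u$ reduced and $|u|\le r$.
\end{enumerate}
A situation on a $k$-box is fair if it extends a future of an initial situation. It is clean if this initial situation can be taken of kind (ii), or of kind (i) with a clean interior.

A situation on a $k$-block, $k\ge1$, is fair if all its parts are fair and at most one of them is not clean. It is clean if all its parts are clean and each of its futures extends $\beta_{k-1}$ on some $(k-1)$-block.
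\end{defn}

\begin{prop}\label{prop:induction}
The cycles can be chosen so that the following holds for every $k\ge0$, where statements about $k$-boxes concern $k\ge1$.
\begin{enumerate}[(A)]
\item All runs from a fair situation on a $k$-block or a $k$-box are defined, and all its futures are rich.
\item Along a run from a fair situation on a $k$-box, each dock holds a parked robot at least once in every $T_k$ consecutive instants. Whenever one dock does, the other holds an idler and the interior is fair. If the box is clean, then so is the interior at these instants.
\item Suppose that in such a run the owner is at position $0$ of the cycle of type $v$, and the next $m_k$ letters spell $v$. Then after these letters the interior extends $\beta_{k-1}$.
\item The situation $(\beta_k,s)$ is clean for every $s\in S$.
\end{enumerate}
\end{prop}

By (A) and Lemma~\ref{lem:step}, fairness and cleanness pass to futures and to extensions. By (A) and (D), the configuration $\beta_k\cdot u$ is defined and rich for every word $u$, and depends only on the element of $\Gamma$ that $u$ represents. In particular, $\beta_{k+1}$ is well defined once the cycles of level $k+1$ are chosen.

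For $k=0$ the proposition is clear. Until the end of Section~\ref{sec:sweeps} we fix $k\ge1$, assume the proposition for all smaller levels, and write $T=T_{k-1}$.

\subsection{The cycles}
Number the sites of a $k$-box $0,1,\ldots,L+1$. A \emph{segment} is a proper subinterval of this box that contains a dock, or the empty set. The \emph{free end} of a nonempty segment is its endpoint nearest to the missing dock. The \emph{pieces} of a segment are the maximal blocks and boxes contained in it, and its remaining single sites. All pieces have level less than $k$.

A situation on a segment is \emph{fair} if the single pieces are idlers, the other pieces are fair, and at most one of them is not clean. It is \emph{clean} if, moreover, all of them are clean. The pieces evolve independently, so all runs from such situations are defined and preserve these properties.

\begin{lem}\label{lem:peel}
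Consider a run from a fair situation on a segment $J$ with free end $z$. If $z$ is a dock of a box contained in $J$, call an instant \emph{suitable} when the robot at $z$ is parked. Otherwise call every instant suitable; in this case the robot at $z$ is an idler. Among any $T$ consecutive instants one is suitable. At a suitable instant, the restriction to $J\setminus\{z\}$ is fair, and it is clean if the situation on $J$ is clean.
\end{lem}
\begin{proof}
In the first case the box is a piece, because a block containing a box goes beyond it on both sides. Deleting $z$ replaces this piece by its interior and its other dock, and (B) applies.

In the second case, either $z$ is a single piece, or it is an endpoint of a piece which is a block. Split this block into its parts, then split the bare block containing $z$, and continue down to a $0$-block, which splits into idlers. By Definition~\ref{def:clean}, no splitting increases the number of pieces that are not clean.
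\end{proof}

Suppose a robot stands next to a held robot. It \emph{writes} a robot $\rho$ with finite stacks by pushing the three stacks of $\rho$, bit by bit, on those of its neighbour. It then \emph{releases} the neighbour by setting its control state to that of $\rho$. The result is an extension of $\rho$.

Let $\Lambda$ bound the lengths of the stacks in $\beta_{k-1}$, in the fresh idler, and in the fresh robots that follow a cycle of level less than $k$ from a command $\park$. In the descriptions below, unused commands order the void action, and none is $\park$.

\smallskip
\emph{Refreshing sweeps.} A refreshing sweep to the right has stages $z=0,1,\ldots,L$. The owner begins stage $z$ at site $z$. The stage has two phases.
\begin{itemize}
\item \emph{Capture} ($T+2$ commands). Order $\catch$ to the right $T$ times, set the right neighbour to $\held$, and exchange places with it.
\item \emph{Refresh} ($3\Lambda+M_{k-1}$ commands). Write a fresh robot on the left neighbour, which is now at site $z$. Release it with one of the last $M_{k-1}$ commands.
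\end{itemize}
The robot written is the fresh idler, unless $z$ is the right dock of a $j$-box with $j<k$. If that box has label $(v,\theta,u)$, the robot written follows the cycle of level $j$ and type $v$ from its right $\park$. Its release is timed so that
\begin{equation}\label{eq:phase}
\text{after $t$ steps of the sweep it is at position } t-\theta \bmod M_j \text{ of its cycle.}
\end{equation}
This is possible since $M_j\le M_{k-1}$. A refreshing sweep to the left is defined in the same way, with left and right interchanged.

\smallskip
\emph{Display sweeps.} A display sweep goes to the right. Each stage $z$ has two more phases between the capture and the refresh: a \emph{writing phase} of $\ell_z$ commands and a \emph{release phase} of $T$ commands. Number the commands of the sweep from $1$, and let $m=m_k$ be the number of the last command in the release phase of stage $L$. Let $t_z$ count the commands from the beginning of the release phase of stage $z$ up to command $m$. Since $t_z$ involves only $\ell_{z+1},\ldots,\ell_L$, we may define
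\[
\ell_z=3(\Lambda+\lambda t_z)\qquad\text{successively for }z=L,L-1,\ldots,0.
\]
All these lengths are now fixed.

Let $v=v_1\ldots v_m$ be reduced, and pick a letter $v_{m+1}\ne v_m$. To decide what to write, we run the desired outcome backwards. We define configurations $y_m,y_{m-1},\ldots,y_0$ on shrinking segments, and indices $i_L>\cdots>i_0$. Let $y_m$ be the fresh idler followed by $\beta_{k-1}$, on $[0,L]$, and let $i_L=m$. Suppose that $y_i$ is defined on $[0,z]$.
\begin{itemize}
\item If $i\ne i_z$, put $y_{i-1}=y_i\cdot v_i$.
\item If $i=i_z$, let $\rho_z$ be the robot of $y_i$ at site $z$. Delete it, and apply $v_i$ to the rest to obtain $y_{i-1}$.
\end{itemize}
For $z<L$, we take as $i_z$ the largest index $i$ in the release phase of stage $z$ at which the instant is suitable in the sense of Lemma~\ref{lem:peel}. By (D) and that lemma, such an index exists and
\begin{equation}\label{eq:rehearsal}
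(y_i,v_{i+1})\text{ is clean for every } i,\quad\text{and every }\rho_z\text{ is quiet.}
\end{equation}
The stacks of $\rho_z$ have length at most $\Lambda+\lambda t_z$, by Lemma~\ref{lem:step}(2).

In the display sweep of \emph{type $v$}, the writing phase of stage $z$ writes $\rho_z$. The modes are used as follows.
\begin{itemize}
\item Command $1$ begins by setting the mode to $\mE$.
\item For $i\le m$, command $i$ changes mode $\mE$ to $\mJ$ if the letter being executed is not $v_i$.
\item After this test, command $i_z$ releases the left neighbour as $\rho_z$ if the mode is $\mE$. Otherwise it orders the void action and sets the mode to $\mR$.
\item The actions of the refresh phases, which are timed by \eqref{eq:phase}, are ordered only in mode $\mR$.
\end{itemize}
Mode $\mR$ can be entered only at a command $i_z$, so each stage contains exactly one release. The robots $\rho_0,\rho_1,\ldots$ are released as long as the letters agree with $v$. After the first disagreement, all releases happen in refresh phases.

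\smallskip
The \emph{cycle of type $v$} consists of, in this order:
\begin{enumerate}[(1)]
\item the display sweep of type $v$;
\item a refreshing sweep to the left, $\idle$, and the left $\park$;
\item a refreshing sweep to the right, $\idle$, and the right $\park$;
\item a refreshing sweep to the left, and one $\idle$ if it is needed to make the length even.
\end{enumerate}
Its length $M_k$ does not depend on $v$ and exceeds $T$.

\subsection{The effect of a sweep}\label{sec:sweeps}

\begin{lem}\label{lem:sweep}
Consider a situation $(x,s)$ on a $k$-box in which the owner is at a dock and is about to begin a sweep towards the other dock. Suppose that its top record is $\bot$ or carries $s$, and that the rest of the box is a fair segment. Then, along every run:
\begin{enumerate}[(1)]
\item all steps of the sweep are defined and all its configurations are rich;
\item at the end the owner is at the other dock and the rest of the box is a fair segment, which is clean if the sweep is refreshing;
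\item if it is the display sweep of type $v$ and the first $m$ letters spell $v$, then after them the interior extends $\beta_{k-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that the sweep goes to the right. The letters form a reduced word, so the owner executes each of them. At any instant, let the \emph{gap} consist of the site of the owner and the site of the robot it holds, if there is one. The \emph{old side} and the \emph{new side} are the segments to the right and to the left of the gap.

\smallskip
\emph{The old side stays fair.} It evolves on its own until its free end is captured. If the free end is a dock of a box contained in the old side, then one of the $T$ orders $\catch$ succeeds, by Lemma~\ref{lem:peel}. Otherwise the free end holds an idler, the orders $\catch$ are void, and the next command holds that idler. In both cases a quiet robot is captured at a suitable instant. So the capture is of type (T2), and the rest of the old side is fair and makes its own step.

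Every other nonvoid action of the owner is performed on a held robot, and every released robot is quiet. Thus the steps of the box are defined provided that the new side can make its own steps, which we verify next.

\smallskip
\emph{Refreshed sites.} Call a site \emph{refreshed} if its robot was released in a refresh phase. A block or box is \emph{completed} when its last site is released. We claim that a block or box consisting of refreshed sites is clean when it is completed. We use induction on its size, recalling that pieces stay clean while they evolve on their own.

A $0$-block consists of idlers. A box extends an initial situation of kind (i) with a clean interior. Now consider a $j$-block with $1\le j<k$. Its parts are clean. Take any future of this block, reached $t$ steps after the beginning of the sweep. Let $v'$ be the word formed by the last $m_j$ letters, and let $\theta=t-m_j\bmod M_j$. The block ends with bare blocks, so the owners of its boxes were released at least one full stage before its completion. A stage lasts more than $T\ge m_j$ steps. Hence, by \eqref{eq:phase}, the owner of the box labelled $(v',\theta,\varnothing)$ was at position $0$ at the instant $t-m_j$. By (C), the interior of this box extends $\beta_{j-1}$ at the instant $t$. This proves the claim.

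In particular, during a refreshing sweep the new side is always clean.

\smallskip
\emph{The new side in a display sweep.} As long as the first $i\le m$ letters agree with $v$, the new side after $i$ steps extends $y_i$. This follows by induction on $i$ from Lemma~\ref{lem:step}(1) and (3): the new side reverses the step that led from $y_i$ to $y_{i-1}$, and if $i=i_z$, the release adds an extension of $\rho_z$ at site $z$. If all $m$ letters agree, we obtain (3), and by (D) the new side is clean from then on.

Otherwise, let $i$ be the first index at which the letter differs from $v_i$. Before this step the new side extends $y_{i-1}$. By \eqref{eq:rehearsal} the situation $(y_{i-1},v_i)$ is clean, and the remaining letters form a run from it. So the pieces present at that instant evolve as clean situations, and all sites added later are refreshed.

Call a block or box \emph{mixed} if it contains both a refreshed site and a site that is not refreshed. Any two mixed intervals intersect, so at most one piece is mixed, and at most one part of any block is mixed. The pieces that are not mixed are clean, or are idlers. A mixed block or box is fair when completed, by induction on its size. Indeed, a $0$-block consists of idlers, a larger block has at most one part that is not clean, and a box extends an initial situation of kind (i). Hence the new side is fair from step $i$ onwards. This proves (2), and shows that all steps are defined.

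\smallskip
\emph{Richness.} We have shown that at every instant each of the two sides carries the configuration of some fair situation. Blocks contained in a piece satisfy (R1) and (R2), by (A) for smaller levels. Any other block meets the gap, which consists of at most two adjacent sites.

If it is a $0$-block, its sites outside the gap are single pieces, so they hold quiet robots. This gives (R2). If it is a $(j+2)$-block, then at least four of its six bare blocks miss the gap, and these are pieces. At most one piece on each side is not clean. So one of these bare blocks is clean, and it contains a $j$-block extending $\beta_j$. This gives (R1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:induction}]
By Lemma~\ref{lem:step}(3), it suffices to prove the statements about boxes for runs from initial situations.

Consider first kind (ii). While the owner waits, the interior runs through configurations $\beta_{k-1}\cdot g$ with $g\in\Gamma$, which are rich. Let $u'$ be the word applied during the wait. Since $|u'|=r\ge|u|$, the reduced form of $u^{-1}u'$ is empty or ends with the last letter of $u'$. By (D) for $k-1$, the interior is therefore clean when the cycle begins. For kind (i) the interior is fair from the start.

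In both cases we can now apply Lemma~\ref{lem:sweep} to one sweep after another. Between sweeps the owner performs void actions and the interior evolves on its own. This gives (A) for boxes, and (C).

A dock is always occupied by the owner, by a held robot, or by a robot with a blank current cell. So a parked robot at a dock is the owner, at one of its two commands $\park$. Each of these is reached within $3M_k+M_k<T_k$ steps and recurs with period $M_k$. At such an instant, either we are in the initial situation, or the last sweep was refreshing and the interior is clean. This gives (B).

The parts of a fair $k$-block evolve independently and are rich. If $k\ge2$, one of its bare blocks is clean, which gives (R1) for the $k$-block itself. This proves (A) for blocks.

It remains to prove (D). All parts of $(\beta_k,s)$ are clean. Let $u$ be a reduced word of length $t$. If $t<2M_k$, consider a box labelled $(v,\theta,u)$. Its owner only waits during $u$, so afterwards its interior extends $\beta_{k-1}\cdot u^{-1}u=\beta_{k-1}$. If $t\ge2M_k$, let $v$ consist of the last $m_k$ letters of $u$, and let $\theta=t-m_k\bmod M_k$. The owner of the box labelled $(v,\theta,\varnothing)$ is at position $0$ at the instant $t-m_k$, and (C) applies.
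\end{proof}

\subsection{The limit system}
Let $\mathscr R$ be the compact space of robots with three infinite stacks. Choose intervals $I_0\subset I_1\subset\cdots$, where $I_k$ is a $k$-block and $I_{k-1}$ is its second bare block. Their union is $\Z$. Let $x^*\in\mathscr R^\Z$ be the configuration whose restriction to each $I_k$ is $\beta_k$ with all stacks padded by zeros.

The steps on the intervals $I_k$ are compatible, because bare blocks evolve on their own. Hence $x^*\cdot g$ is defined for every $g\in\Gamma$, and it is rich on every $I_k$. Put
\[
W=\overline{\{\sigma^n(x^*\cdot g):n\in\Z,\ g\in\Gamma\}}\subseteq\mathscr R^\Z .
\]
The partitions of $\Z$ into sites and adjacent pairs form a compact space, so being joined by an $s$-step is a closed relation. By Lemma~\ref{lem:step}, the formula $\tau_sw=w\cdot s$ defines a continuous involution of $W$ commuting with $\sigma$.

\begin{prop}\label{prop:W}
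The system $(W,\sigma)$ is minimal, and no probability measure on $W$ is invariant under $\sigma,\tau_a,\tau_b,\tau_c$.
\end{prop}
\begin{proof}
Fix $j$. By (R1), every sufficiently long interval contains a translate of $I_j$ on which $x^*\cdot g$ extends $\beta_j$, and the required length does not depend on $g$. This property passes to all points of $W$. The stacks of $\beta_j$ have length at least $j$, so letting $j\to\infty$ we see that $x^*$ lies in the orbit closure of every point of $W$. Thus the orbit closure of $x^*$ is the only minimal subset of $W$. Each $\tau_s$ must preserve it. It therefore contains all points $x^*\cdot g$, and equals $W$.

Let $C_s$ be the clopen set of points whose history at site $0$ begins with a record carrying $s$. These three sets are disjoint. The sequences $\chi_s(w)$ and $\chi_s(\tau_sw)$ differ at every site where the $s$-step from $w$ is of type (T1).

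Let $w=x^*\cdot g$. A quiet robot is of type (T1) unless it is acted upon by a neighbour that is not quiet. By (R2), a $0$-block has at most two robots that are not quiet. Each acts on at most one other robot, and at most two more are acted upon from outside the block. So at most six sites of a $0$-block are not of type (T1). Consecutive $0$-blocks are separated by at most two docks. Hence, among any $n$ consecutive sites, the two sequences agree at no more than $8(n/32+2)$ sites. This bound passes to all points of $W$, and gives
\[
\dbar\big(\chi_s(w),\chi_s(\tau_sw)\big)\ge\tfrac34\qquad\text{for all }w\in W,\ s\in S.
\]
Proposition~\ref{prop:dbar} completes the proof.
\end{proof}

\section{Minimal shift spaces without characteristic measures}\label{sec:examples}

It remains to make the alphabet finite. We store each robot in a plane, with many copies of each bit, and with deep bits repeated less often than shallow ones.

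\subsection{Storing a stack in the plane}
For $x\in\Z$, let $\nu(x)$ be the exponent of $2$ in $3x-1$, which is always finite. The set $\{\nu\ge k\}$ is a residue class modulo $2^k$, and $\{\nu=k\}$ is a residue class modulo $2^{k+1}$. If $\nu(x)=k$, then exactly one of the numbers $x\pm2^k$, which we denote by $x'$, has $\nu(x')=k+1$. Put
\[
P_k=\{(x,y)\in\Z^2:\nu(x)=\nu(y)=k\}.
\]
Join each $p=(x,y)\in P_k$ to $p'=(x',y')\in P_{k+1}$ by the lattice path that goes first horizontally and then vertically. It has length $2^{k+1}$. For $0\le i<2^{k+1}$, place a \emph{node} $(p,i)$ at the $i$th site of this path. Its \emph{generation} is $k$ and its \emph{depth} is $2^{k+1}-2+i$.

The \emph{successor} of $(p,i)$ is $(p,i+1)$, or $(p',0)$ if $i=2^{k+1}-1$. The \emph{predecessor} of $(p,i)$ is $(p,i-1)$ if $i>0$. If $i=0$ and $k\ge1$, it is the last node on the path from $p-(2^{k-1},2^{k-1})$.

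\begin{lem}\label{lem:plane}
\begin{enumerate}[(1)]
\item A node of depth $n$ has a successor of depth $n+1$ and, if $n>0$, a predecessor of depth $n-1$. Both lie at adjacent sites.
\item The nodes of depth $0$ lie exactly at the sites of $2\Z^2$.
\item The site $(x,y)$ holds at most three nodes, each of generation $\nu(y)$ or $\nu(x)-1$.
\item For every finite $F\subset\Z^2$ there is $N$ such that translations by $2^N\Z^2$ preserve the nodes on $F$, their depths, and the relative positions of their successors and predecessors.
\end{enumerate}
\end{lem}
\begin{proof}
Items (1) and (2) follow from the definitions. The nodes $(p,i)$ of generation $k$ with $i<2^k$ lie in rows with $\nu=k$, at distinct sites. Those with $i\ge2^k$ lie in columns with $\nu=k+1$. A site holds at most two of the latter, one from a path that reaches the column from the left and one from the right. This proves (3). Generation $k$ is invariant under $2^{k+2}\Z^2$, so (4) holds whenever $N\ge\max\{\nu(x),\nu(y)\}+2$ for all $(x,y)\in F$.
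\end{proof}

Give each site three slots, one for each of the three kinds of node in this proof. The \emph{wiring} at a site records which slots are occupied, which nodes have depth $0$, and the relative positions and slots of their successors and predecessors. It takes finitely many values.

For $w\in W$ define a configuration $\Phi(w)$ on $\Z^2\times\Z$. Its symbol at $(p,z)$ consists of
\begin{itemize}
\item the wiring at $p$;
\item the control state of the robot $w_z$;
\item for each node at $p$, of depth $n$ say, the bits number $n$ of the three stacks of $w_z$, counted from $0$.
\end{itemize}
These symbols belong to a finite alphabet $\alf$. Let $X\subseteq\alf^{\Z^3}$ be the closure of the set of all translates of the configurations $\Phi(w)$, $w\in W$.

\begin{prop}\label{prop:lift}
There are involutions $\hat\tau_s\in\Aut(X)$ and a continuous map $\pi\colon X\to W$ such that $\pi\hat\tau_s=\tau_s\pi$, and $\pi$ carries the translation by $(p,z)$ to $\sigma^z$.
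\end{prop}
\begin{proof}
Every site of the plane is within distance $1$ of a node of depth $0$, in the maximum norm. Following successors from this node, we read the top $n$ bits of the stacks of $w_z$ within distance $n+1$ of any site $(p,z)$. This procedure makes sense on all of $X$ and defines $\pi$. It is continuous, and sends the translate of $\Phi(w)$ by $(p,z)$ to $\sigma^zw$.

We claim that $\Phi(\tau_sw)$ is obtained from $\Phi(w)$ by a sliding block code. The wiring does not change. Near $(p,z)$ we can read the control states and the top $\lambda$ bits of $w_{z-1},w_z,w_{z+1}$. By Lemma~\ref{lem:step}(2), these determine the new control state, the site $z+\delta$ from which the new robot comes, and the prefix replacement in each stack.

Consider a node of depth $n$ at $p$ and one of the stacks. Following predecessors at most $\lambda$ times, we find out whether $n$ lies within the new prefix, and if so we find $n$ and the new bit. Otherwise the new bit is the old bit number $n+e$ of the robot $w_{z+\delta}$, for a known $e$ with $|e|\le\lambda$. We read it in the plane $z+\delta$, after following $|e|$ successors or predecessors. This proves the claim.

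The code maps $X$ into $X$. It squares to the identity and satisfies $\pi\hat\tau_s=\tau_s\pi$ on a dense subset, hence everywhere.
\end{proof}

\begin{prop}\label{prop:X}
The shift space $X$ is minimal and free. The number of its patterns on a cube of side $n$ is at most $2^{O(n^2)}$.
\end{prop}
\begin{proof}
Every pattern of $X$ is part of the restriction of some $\Phi(w)$ to a finite set $F\times[-n,n]$. This restriction is the same for all points in a neighbourhood $U$ of $w$. Since $W$ is minimal, the sets $\{z:\sigma^zw'\in U\}$, $w'\in W$, have uniformly bounded gaps. For each such $z$, Lemma~\ref{lem:plane}(4) shows that the pattern occurs in $\Phi(w')$ at all positions of $2^N\Z^2\times\{z\}$. So it occurs in every sufficiently large cube of every $\Phi(w')$, and hence of every point of $X$. Thus $X$ is minimal.

Suppose that $(p,z)$ fixes a point of $X$. By minimality it fixes all points, so $\sigma^z$ is the identity on $W$. If $z\ne0$, then $W$ is finite and its uniform measure contradicts Proposition~\ref{prop:W}. Hence $z=0$ and $p$ is a period of the wiring. The wiring determines the depths, through predecessors, and so determines each $P_k$. Therefore $p\in2^{k+1}\Z^2$ for all $k$, that is, $p=0$.

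Finally, take $K$ with $n\le2^K<2n$. A square of side $n$ meets at most one row and one column with $\nu\ge K$. Away from these, all nodes have generation less than $K$ and depth less than $4n$. The wiring and the depths there are determined by the position of the square modulo $2^{K+2}$. So a pattern of $\Phi(w)$ on a cube of side $n$ is determined by this position, by the control states and the top $4n$ bits of the stacks of $n$ robots, and by at most $2n^2$ further symbols.
\end{proof}

\subsection{The examples}

\begin{thm}\label{thm:main}
For every $d\ge3$ there is a free minimal shift space over $\Z^d$, with a finite alphabet and zero topological entropy, that has no characteristic measure. It has three automorphisms of order two that preserve no common Borel probability measure.
\end{thm}
\begin{proof}
For $d=3$ take $X$. By Proposition~\ref{prop:X} it is free, minimal and of zero entropy. Suppose that $\hat\tau_a,\hat\tau_b,\hat\tau_c$ preserve a probability measure. Average its translates over large cubes and pass to a weak$^*$ limit. The limit is preserved by these involutions and by all translations. By Proposition~\ref{prop:lift}, its image under $\pi$ is invariant under $\sigma,\tau_a,\tau_b,\tau_c$, contrary to Proposition~\ref{prop:W}. None of the involutions is the identity, by the $\dbar$ estimate in the proof of that proposition.

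For $d>3$, take the product of $X$ with $d-3$ Sturmian shifts, and let each additional generator of $\Z^d$ act on its own factor. This action is conjugate to a shift space, and it is free, minimal and of zero entropy. The involutions act on the factor $X$, and a measure preserved by all three would project to such a measure on $X$.
\end{proof}

\begin{cor}\label{cor:quot}
Every countable group that has $\Z^3$ as a quotient admits a minimal shift space without a characteristic measure. This includes the free groups of rank at least three and the fundamental groups of closed orientable surfaces of genus at least two.
\end{cor}
\begin{proof}
Let the group act on $X$ through the quotient map. The action is minimal and expansive on a zero-dimensional compact metric space, so it is conjugate to a shift space. It commutes with $\hat\tau_a,\hat\tau_b,\hat\tau_c$.
\end{proof}

\begin{rem}[Some open questions]
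The construction uses one direction for the line of robots and two for storing their stacks, and we do not know how to save a dimension. Is there a minimal shift space over $\Z^2$ without a characteristic measure? Can a minimal example over some $\Z^d$ be of finite type? Which countable groups admit a free minimal example?
\end{rem}

\begin{thebibliography}{99}

\bibitem{Bennett} C.~H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. \textbf{17} (1973), 525--532.

\bibitem{CKKK} M.~E. Can, J.~Konieczny, M.~Kupsa and D.~Kwietniak, \emph{Minimal and proximal examples of $\dbar$-stable and $\dbar$-approachable shift spaces}, arXiv:2308.13967.

\bibitem{CCKP} S.~Coles, V.~Cyr, B.~Kra and R.~Pavlov, \emph{Stable covers of subshifts}, arXiv:2602.04097.

\bibitem{CK} V.~Cyr and B.~Kra, \emph{Characteristic measures for language stable subshifts}, arXiv:2101.12669.

\bibitem{CKP} V.~Cyr, B.~Kra and S.~Petite, \emph{Strong approximations of shifts and the characteristic measures problem}, arXiv:2307.06451.

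\bibitem{FSZ} J.~Frisch, B.~Seward and A.~Zucker, \emph{Minimal subdynamics and minimal flows without characteristic measures}, arXiv:2203.04875.

\bibitem{FT} J.~Frisch and O.~Tamuz, \emph{Characteristic measures of symbolic dynamical systems}, arXiv:1908.02930.

\bibitem{FW} H.~Furstenberg and B.~Weiss, \emph{On almost 1--1 extensions}, Israel J. Math. \textbf{65} (1989), 311--322.

\bibitem{KKK} J.~Konieczny, M.~Kupsa and D.~Kwietniak, \emph{On $\dbar$-approachability, entropy density and $\mathscr B$-free shifts}, Ergodic Theory Dynam. Systems \textbf{43} (2023), 943--970.

\bibitem{MR} C.~Mead and M.~Rem, \emph{Cost and performance of VLSI computing structures}, IEEE J. Solid-State Circuits \textbf{14} (1979), 455--462.

\end{thebibliography}

\end{document}
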